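# Sharp moment asymptotics for the critical 2d SHF at every coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $L^N$-norm of the critical two-dimensional stochastic heat flow up to a factor $1+o(1)$ as $N\to\infty$, in terms of the binding energy $B_N$ of the $N$-body delta-Bose gas. At fixed coupling the $N$-th moment equals $e^{tB_N}(N/B_N)^{N-1}(\mathfrak c\,m_t+o(1))^N$, where $m_t$ is explicit and $\mathfrak c$ is a universal variational constant. This gives the optimal form of the upper bound of Li and Wang. The theorem of Frank and Seiringer had sharpened that bound at the level of its double logarithm. We also let the coupling depend arbitrarily on $N$, and describe the whole transition from weak noise to the formation of an $N$-particle droplet.

*AMS 2020:* 60H15, 60F10, 81V73. *Keywords:* stochastic heat flow; delta-Bose gas; high moments; Townes soliton.

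## 1. Introduction

The critical 2d stochastic heat flow (SHF) is a random measure $Z_t^\theta(dx,dy)$, with coupling $\theta\in\mathbb R$, constructed by Caravenna, Sun and Zygouras [CSZ]. By Tsai [T], it is the limit of the fundamental solution of
$$\partial_t\mathsf X=\tfrac12\Delta\mathsf X+\beta_\varepsilon\mathsf X\xi_\varepsilon,\qquad \frac{2\pi}{\beta_\varepsilon^2}=\log\frac1\varepsilon-\frac\theta2+c_\phi+o(1).\tag{1.1}$$
Here $\xi_\varepsilon$ is white noise mollified in space by $\phi_\varepsilon=\varepsilon^{-2}\phi(\cdot/\varepsilon)$. Its moments are given by the Hamiltonian $H=H_N^\theta$ of the delta-Bose gas on $L^2(\mathbb R^{2N})$ [GQT, T]:
$$\mathbb E\prod_{i=1}^NZ^\theta_t(h_i,f_i)=\Big\langle\bigotimes_ih_i,\ e^{-tH}\bigotimes_if_i\Big\rangle.\tag{1.2}$$
We write $B_N=B_N(\theta):=-\inf\sigma(H)$ and $b_N:=B_N/N$.

Gu, Quastel and Tsai [GQT] bounded the $N$-th moment by $\exp(e^{CN^2})$. Ganguly and Nam [GN] proved the lower bound $\exp(e^{cN})$. Let $G_t$ be the planar heat kernel. Li and Wang [LW, Theorem 2.2] considered test functions with
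$$0\le h\le C,\qquad 0\le f\le CG_\nu\quad\text{for some }C,\nu>0,\tag{UBH}$$
and proved that $\mathbb E[Z_t^\theta(h,f)^N]\le\exp(te^{CN\log N})$ for $t\ge1$. Frank and Seiringer [FS, Theorem 1] then confirmed predictions of Rajeev [R] and of Hammer and Son [HS]:
$$\log B_N(\theta)=\theta+\big(4\pi/\lambda_c+o(1)\big)N.\tag{1.3}$$
Here $\lambda_c\approx5.85$ is the best constant in the Gagliardo–Nirenberg inequality
$$\lambda_c\|u\|_4^4\le\|u\|^2\|\nabla u\|^2,\qquad u\in H^1(\mathbb R^2),\tag{1.4}$$
and $\|\cdot\|$ is the $L^2$-norm. Through the spectral bound $\mathbb E[Z_t^\theta(h,f)^N]\le e^{tB_N}\|h\|^N\|f\|^N$, this removes the factor $\log N$.

We show that the spectral bound is itself too large by a factor $\exp((4\pi/\lambda_c+o(1))N^2)$. We find the correct prefactor up to $e^{o(N)}$, and we do so for every choice of $\theta=\theta_N$.

## 2. Main results

### 2.1. Part I: Fixed coupling

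A *control* is a smooth function $W\in L^2([0,t]\times\mathbb R^2)$ that is bounded together with all its derivatives. Given $\lambda\ge0$, let $u_s=U^W_sg$ solve
$$\partial_su=\tfrac12\Delta u+\lambda\big(W_s-\tfrac12\|W_s\|^2\big)u,\qquad u_0=g.\tag{2.1}$$
With $\hat u=u/\|u\|$, integration by parts gives
$$-2\,\partial_s\log\|u_s\|=\|\nabla\hat u_s\|^2-\lambda\|\hat u_s\|_4^4+\lambda\|W_s-\hat u_s^2\|^2.\tag{2.2}$$
So $\|u_s\|$ is nonincreasing when $\lambda\le\lambda_c$. For $\lambda=\lambda_c$, define
$$\mathcal N(g):=\lim_{T\to\infty}\sup_W\|U_T^Wg\|,\qquad \mathfrak c:=e^{-1}\mathcal N\big(e^{-|\cdot|^2}\big)^2.$$
We will see that $0<\mathfrak c\le\pi/(2e)$. Finally, set
$$m_t(h,f):=\sup_{x,y}\,h(x)f(y)e^{-|x-y|^2/2t}.$$

**Theorem 2.1.** *Let $h,f$ be nonzero and satisfy (UBH). Let $\theta$ be fixed or, more generally, let $\theta=\theta_N$ satisfy $b_N\to\infty$.*

*(i) Uniformly in $t\ge1$,*
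$$\mathbb E[Z_t^\theta(h,f)^N]\le e^{tB_N}\,b_N^{1-N}\,\big(\mathfrak c\,\|h\|_\infty\|f\|_\infty+o(1)\big)^N,$$
*with equality when $h$ is constant and $f$ is continuous.*

*(ii) If $h,f$ are continuous and $t>0$ is fixed, then*
$$\mathbb E[Z_t^\theta(h,f)^N]=e^{tB_N}\,b_N^{1-N}\,\big(\mathfrak c\,m_t(h,f)+o(1)\big)^N.$$

*(iii) For fixed $\theta$ and $t$, there are numbers $A_N=(\mathfrak c+o(1))^N$, independent of $h$ and $f$, with the following property. If $h,f$ are Lipschitz and $f$ has compact support, then*
$$\mathbb E[Z_t^\theta(h,f)^N]=(1+o(1))\,A_N\,e^{tB_N}\,b_N^{1-N}\iint h(x)^NG_{t/N}(y-x)f(y)^N\,dx\,dy.$$

The binding energy enters these formulas as an exact parameter. We do not refine (1.3), and we do not determine the subexponential part of $A_N$. At fixed $\theta$, the logarithm of the prefactor is exponentially small compared with $tB_N$. No expansion of $\log\log\mathbb E[Z^N]$ in powers of $1/N$ could therefore detect it.

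### 2.2. Part II: Weak coupling and the droplet transition

It remains to treat couplings for which $b_N$ stays bounded. Put $\lambda_N:=4\pi N/|\theta_N|$. Along subsequences,
$$b_N\to b\in[0,\infty),\qquad\lambda_N\to\lambda.\tag{2.3}$$
By (1.3), we then have $\theta_N\to-\infty$ and $\lambda\le\lambda_c$, with $\lambda=\lambda_c$ if $b>0$. Let $\gamma_{s,x}:=e^{-|\cdot-x|^2/2s}$, and define
$$\mathcal M_t^\lambda(h,f):=\sup_W\,\langle U_t^Wh,f\rangle,$$
$$\mathcal D_t^b(h,f):=\sup_{\substack{s_1,s,s_2>0\\ s_1+s+s_2=t}}\ \sup_{x,y}\ \mathcal N(h\gamma_{s_1,x})\,e^{bs-|x-y|^2/2s}\,\mathcal N(f\gamma_{s_2,y}).$$

**Theorem 2.2.** *Assume (UBH) and (2.3), and fix $t>0$. Then*
$$\lim_{N\to\infty}\|Z_t^{\theta_N}(h,f)\|_{L^N}=\begin{cases}\mathcal M_t^\lambda(h,f),&b=0,\\ \max\{\mathcal M_t^{\lambda_c}(h,f),\ \mathcal D_t^b(h,f)\},&b>0,\end{cases}$$
*and the limit is finite.*

In $\mathcal D^b_t$, the particles collapse to a droplet at $x$ by time $s_1$. The droplet travels to $y$, collecting binding energy, and then dissolves.

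The closest earlier work is that of Le Doussal [LD]. From a diagrammatic argument he predicted a weak-noise rate function whose Legendre transform is $\lambda\log\mathcal M_t^\lambda$, as well as the threshold $\lambda_c$. He also described optimal histories built on Townes profiles of varying scale. The case $b=0$ confirms his prediction for moments, including at the threshold.

A subsequence argument combines the two theorems.

**Corollary 2.3.** *Fix $t>0$ and nonzero continuous $h,f$ satisfying (UBH). There are $c,C,N_0>0$ such that, for all $N\ge N_0$ and all $\theta\in\mathbb R$,*
$$c^N\le(1+b_N)^{N-1}e^{-tB_N}\,\mathbb E[Z_t^\theta(h,f)^N]\le C^N.$$

### 2.3. Outline and notation

Section 4 bounds $H$ from below, locally in the empirical measure and at every length scale. Sections 5 and 6 give the mean-field lower bound and the full upper bound in Theorem 2.2. Section 7 shows that a Townes product state attains the growth rate $B_N$ for all times, with a loss of only $e^{o(N)}$. The key fact there is that the semigroup maps product states to mixtures of nonnegative product states. Section 8 connects this microscopic state to macroscopic data, and Section 9 proves Theorem 2.1.

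For $X=(x_1,\dots,x_N)$, let $\mu_X=N^{-1}\sum_i\delta_{x_i}$. The operator $\mathsf T_z$ translates every particle by $z$. We write $f^{(r)}=r^{-1}f(\cdot/r)$, and $D(x,r)$ for a disc. Test functions are nonnegative, and $o(1)$ refers to $N\to\infty$.

## 3. Preliminaries

### 3.1. The regularized model and the diagrammatic representation

Take $\phi$ to be a smooth radial probability density supported in $D(0,1/2)$. Put
$$H_\varepsilon=-\tfrac12\Delta-\sum_{i<j}V_\varepsilon(x_i-x_j),\qquad V_\varepsilon=\beta_\varepsilon^2\,\phi_\varepsilon*\phi_\varepsilon,\qquad B_\varepsilon=-\inf\sigma(H_\varepsilon).$$
We use the following known facts, for fixed $N$ and $\theta$.

* If $\mathsf X\ge0$ solves (1.1) with initial datum $g$, then $e^{-sH_\varepsilon}g^{\otimes N}=\mathbb E\,\mathsf X_s^{\otimes N}$.
* As $\varepsilon\to0$, the operators $H_\varepsilon$ are uniformly bounded below and $e^{-sH_\varepsilon}\to e^{-sH}$ strongly [GQT]. The resolvents converge in norm [GH], so $B_\varepsilon\to B_N$.
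* The kernel of $e^{-sH}$ is a sum of nonnegative diagrams [GQT, Section 2], [LW, Theorem 3.1]. A diagram consists of successive pair collisions, with consecutive pairs distinct. A collision from $(a,x)$ to $(a',y)$ has weight $\mathfrak s^\theta(a'-a)G_{(a'-a)/2}(y-x)$, where
$$\mathfrak s^\theta(v)=4\pi\int_0^\infty\frac{v^{u-1}e^{\theta u}}{\Gamma(u)}\,du.$$
All other lines carry heat kernels, and the vertices are integrated over space and time.

### 3.2. Symmetries

**Lemma 3.1.** *Let $\Xi,\Xi'\in L^2(\mathbb R^{2N})$ be nonnegative with compact support.*

*(a) $\|Z^\theta_{r^2s}(h^{(r)},f^{(r)})\|_{L^N}=\|Z_s^{\theta+2\log r}(h,f)\|_{L^N}$ and $B_N(\theta)=e^\theta B_N(0)$.*

*(b) For $r\ge1$, $\ \|Z^\theta_s(h,f)\|_{L^N}\ge\|Z^\theta_{s/r}(h,(f\gamma_{s,0})^{(1/r)})\|_{L^N}$.*

*(c) There is a measure $\nu\ge0$, carried by the differences of the barycentres of points of $\operatorname{supp}\Xi'$ and $\operatorname{supp}\Xi$, such that*
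$$\langle\Xi,e^{-s(H+B_N)}\mathsf T_z\Xi'\rangle=\int G_{s/N}(z+a)\,\nu(da).\tag{3.1}$$
*Its total mass $\langle\!\langle\Xi,\Xi'\rangle\!\rangle_s$ is a positive semidefinite form. Moreover, $\langle\!\langle\Xi,\Xi\rangle\!\rangle_s$ is nonincreasing in $s$ and is at most $\int\langle\Xi,\mathsf T_z\Xi\rangle\,dz$.*

*(d) If the supports are at distance $L$, then $\langle\Xi,e^{-s(H+B_N)}\Xi'\rangle\le e^{-L^2/2s}\|\Xi\|\|\Xi'\|$.*

*Parts (c) and (d) also hold for $H_\varepsilon+B_\varepsilon$.*

*Proof.* Part (a) follows from $r^2\mathfrak s^\theta(r^2v)=\mathfrak s^{\theta+2\log r}(v)$.

For (b), apply the Appell transformation to each diagram. Let $\kappa=(r-1)/s$, $r_a=1+\kappa a$, $(\tilde a,\tilde x)=(a,x)/r_a$ and $\zeta(a,x)=\kappa|x|^2/2r_a$. Then
$$G_{a'-a}(y-x)=(r_ar_{a'})^{-1}G_{\tilde a'-\tilde a}(\tilde y-\tilde x)\,e^{\zeta(a,x)-\zeta(a',y)}.$$
The same holds for $G_{(a'-a)/2}$ with $2\zeta$ in place of $\zeta$, so the exponentials cancel at every vertex. Each vertex meets three lines, and $da\,dx=r_a^4\,d\tilde a\,d\tilde x$. A collision therefore carries
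$$r_ar_{a'}\,\mathfrak s^\theta(a'-a)=\mathfrak s^{\theta+\log(r_ar_{a'})}(\tilde a'-\tilde a)\ge\mathfrak s^\theta(\tilde a'-\tilde a).$$
At the two ends, use $\zeta(0,x)\ge0$ and $\zeta(s,y)\le|y|^2/2s$.

For (c), separate the free centre of mass, as in [LW, Proposition 10.4]. The total mass is $\langle\bar\Xi,e^{-s(H_{\rm rel}+B_N)}\bar\Xi'\rangle$. Here $H_{\rm rel}+B_N\ge0$, and $\bar\Xi$ is a fixed multiple of the integral of $\Xi$ over the centre of mass.

For (d) we use Davies' method [D]. If $F_s(X)$ is bounded and Lipschitz, then $\psi_s=e^{F_s}e^{-s(H_\varepsilon+B_\varepsilon)}\Xi$ satisfies
$$\tfrac12\partial_s\|\psi_s\|^2=-\big\langle\psi_s,\big(H_\varepsilon+B_\varepsilon-\partial_sF-\tfrac12|\nabla F|^2\big)\psi_s\big\rangle.\tag{3.2}$$
Take $F=\kappa\min\{\operatorname{dist}(\cdot,\operatorname{supp}\Xi),L\}$, optimize over $\kappa$, and let $\varepsilon\to0$. ∎

### 3.3. Reduction to one particle

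Define
$$(h,f)_s:=e^{-sb_N}\|Z_s^\theta(h,f)\|_{L^N},\qquad[h,f]_s:=\langle\!\langle h^{\otimes N},f^{\otimes N}\rangle\!\rangle_s^{1/N}=\Big(\int(h,\mathsf T_zf)_s^N\,dz\Big)^{1/N}.$$
Both are symmetric and monotone. By Minkowski's inequality they are sublinear in each argument. On the diagonal, both are nonincreasing in $s$. Since $(h,f)_s\le\|h\|\|f\|$, the first is Lipschitz on bounded sets of $L^2$, uniformly in $N$, $\theta$ and $s$.

**Lemma 3.2.** *Given $h,g\in L^2$ and $s>0$, there is $w\ge0$ such that $\|w\|\le\|h\|$, $\langle w,g\rangle=(h,g)_s$, and*
$$(h,f)_{s+s'}\ge(w,f)_{s'}\qquad\text{for all }f\text{ and all }s'>0.$$

*Proof.* Let $Y\ge0$ have norm one in $L^{N/(N-1)}$ and satisfy $\mathbb E[YZ_s(h,g)]=\|Z_s(h,g)\|_{L^N}$. Define $w$ by $\langle w,u\rangle=e^{-sb_N}\mathbb E[YZ_s(h,u)]$. Hölder's inequality gives $\langle w,u\rangle\le(h,u)_s$ for all $u\ge0$. Hence $\|w\|\le\|h\|$, and
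$$\langle w^{\otimes N},u^{\otimes N}\rangle\le\langle e^{-s(H+B_N)}h^{\otimes N},u^{\otimes N}\rangle.$$
Apply this to the random function $u(x)=Z_{s'}(G_\delta(\cdot-x),f)$, which satisfies $\mathbb Eu^{\otimes N}=e^{\delta\Delta/2}e^{-s'H}f^{\otimes N}$. Take expectations and let $\delta\to0$. ∎

### 3.4. Townes profiles

Let $Q>0$ be the radial optimizer of (1.4) with $\|Q\|=\|\nabla Q\|=1$, and put $Q_{\ell,z}=\mathsf T_zQ^{(\ell)}$. Optimizers exist, are unique up to symmetries, and optimizing sequences are compact modulo symmetries [W, K, L]. Consequently:

**(S)** *For every $\delta>0$ there is $\eta>0$ with the following property. If $u\ge0$, $0<\|u\|\le1$ and $\|\nabla u\|^2\le(1+\eta)\lambda_c\|u\|_4^4$, then $\|u-Q_{\ell,z}\|\le\delta$ for $\ell=1/\|\nabla u\|$ and some $z$.*

For $\lambda=\lambda_c$ and $W=Q^2$, the generator in (2.1) is $\frac12\Delta+\lambda_cQ^2-\frac12$. It annihilates $Q>0$ and has essential spectrum $(-\infty,-\frac12]$. Therefore
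$$U_T^{Q^2}\to|Q\rangle\langle Q|\quad\text{in operator norm as }T\to\infty.\tag{3.3}$$
The functional $\mathcal N$ is monotone, $1$-Lipschitz on $L^2$, and invariant under translations and under $g\mapsto g^{(r)}$. By (3.3), $\langle g,Q_{\ell,z}\rangle\le\mathcal N(g)\le\|g\|$. This gives the stated bounds on $\mathfrak c$.

We also need a local form of (1.4). If $\|u\|\le1$ and $\int_{D(x,r)}u^2\le m<m'$ for every $x$, then
$$\lambda_c\|u\|_4^4\le m'\|\nabla u\|^2+C_{m,m'}r^{-2}.\tag{3.4}$$
To see this, apply (1.4) to $u\,\mathsf T_z\zeta$, where $0\le\zeta\le1_{D(0,r)}$ is smooth and close to this indicator, and integrate over $z$.

**Lemma 3.3.** *If $g\ge0$ and $0<a<\mathcal N(g)$, then $\mathcal M_T^{\lambda_c}(g,Q_{\ell,z})>a$ for some $T,\ell,z$.*

*Proof.* By Lipschitz continuity we may take $g\in C_c^\infty$. Fix $a'\in(a,\mathcal N(g))$. For each $T$, choose $W$ such that $u_s=U_s^Wg$ has norm at least $a'$ on $[0,T]$. Fix $\eta$ small. If $\hat u_s$ satisfies the hypothesis of (S) for some $s>0$, we are done.

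Otherwise, (2.2) bounds $\int_0^T\|\nabla\hat u_s\|^2ds$ and $\int_0^T\|W_s\|^2ds$ uniformly in $T$. Applying (1.4) to $u^{3/4}$ gives $\partial_s\int u^{3/2}\le C\|W_s\|^2\int u^{3/2}$. So $\|\hat u_s\|_{3/2}\le C$. The inequality $1=\|\hat u\|\le C\|\nabla\hat u\|^{1/4}\|\hat u\|_{3/2}^{3/4}$ then gives $\|\nabla\hat u_s\|\ge c$. This is impossible for large $T$. ∎

## 4. Local energy bounds

In this section we assume (2.3). Statements about $H_\varepsilon$ are made for large $N$ and $\varepsilon<\varepsilon_0(N)$. The threshold is chosen so that $\varepsilon\le e^{-N}$, $\beta_\varepsilon\le N^{-2}$, $|B_\varepsilon-B_N|\le1$, and (4.1) below holds.

### 4.1. An inequality at all scales

Let $\Upsilon$ be the radial solution of $\Delta\Upsilon+V_\varepsilon\Upsilon=0$ with $\Upsilon(0)=1$. The function $q=-r\Upsilon'/\Upsilon$ solves $rq'=r^2V_\varepsilon+q^2$, so it is increasing. Since $\Upsilon=1+O(\beta_\varepsilon^2)$ on $[0,\varepsilon]$, we have $1/q(\varepsilon)=2\pi/\beta_\varepsilon^2+O(1)$. Solving the equation beyond $\varepsilon$ gives, for $0<R\le1$,
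$$\bar q:=q(R\vee\varepsilon),\qquad\Lambda:=2\pi N\bar q=\frac{4\pi N}{|\theta|-2\log(R\vee\varepsilon)+O(1)}\le\lambda+o(1).\tag{4.1}$$
Let $\chi(r)=\int_{|y|>r}\phi*\phi$. We remove a Jastrow factor of range $R$ by setting
$$\mathbf k(x)=\chi\Big(\frac{|x|}R\Big)\frac{q(|x|)\,x}{|x|^2},\qquad A_i=\sum_{j\ne i}\mathbf k(x_i-x_j),\qquad\nabla_A=\nabla+A.$$
For small $\eta>0$, let $\varphi=(1-\eta)\phi+\eta\,ce^{-\sqrt{1+|x|^2}}$, where $c$ makes $\varphi$ a probability density. Put $\varphi_R=R^{-2}\varphi(\cdot/R)$. To a configuration $X$ we associate the functions
$$\rho=\mu_X*\varphi_R,\qquad u=\sqrt{\rho+\delta}-\sqrt\delta,\qquad\text{where }\delta=N^{-1/2}R^{-2}.$$
Note that $u^2\le\rho$.

Fix $\alpha=\alpha(\eta)\le\eta$ sufficiently small. Let $\mathsf r(X)$ be the least radius of a closed disc containing at least $n:=\alpha N$ particles. This function is $1$-Lipschitz.

Fix $R_0\le1$ and let $R_k=2^{-k}R_0$. Choose Lipschitz functions $\zeta_k\ge0$ on $(0,\infty)$ with $\sum\zeta_k^2=1$ and $\sum|\zeta_k'|^2\le C\sum R_k^{-2}\zeta_k^2$. We take $\zeta_0$ supported in $[4R_0,\infty)$, and $\zeta_k$ supported in $[4R_k,16R_k]$ for $k\ge1$. Write $\psi_k=\zeta_k(\mathsf r)\psi$. In the $k$-th term below, $A$, $\Lambda_k$ and $u_k$ are taken at $R=R_k$.

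**Proposition 4.1.** *There is a constant $C_0$, independent of $\eta$ and $R_0$, such that every real $\psi\in H^1(\mathbb R^{2N})$ satisfies*
$$\frac2N\langle\psi,H_\varepsilon\psi\rangle\ge\sum_{k\ge0}\Big\{\frac\eta N\|\nabla_A\psi_k\|^2+\int\psi_k^2\,E_k\Big\}-o(1)\|\psi\|^2,\tag{4.2}$$
*where $E_k(X)=(1-C_0\eta)\|\nabla u_k\|^2-\Lambda_k\|u_k\|_4^4$. On the support of $\zeta_k(\mathsf r)$,*
$$c\alpha^2R_k^{-2}\,1_{k\ge1}\le\|u_k\|_4^4\le C\alpha R_k^{-2}.\tag{4.3}$$

*Proof.* In Steps 1–3 we fix $R$, assume that $\psi$ is supported in $\{\mathsf r>3R\}$, and rescale to $R=1$. Every disc of radius $3$ then contains fewer than $n$ particles. By density and Hardy's inequality in codimension four, we may take $\psi\in C_c^\infty$, vanishing near triple coincidences.

Let $\Pi$ be the number of pairs $(i,j)$ with $|x_i-x_j|\le3$. Counting particles in small squares gives $\Pi\le CN^2\|\mu_X*\phi\|^2$. For any vector field $F$, expanding $\|\nabla_A\psi+F\psi\|^2\ge0$ gives
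$$\|\nabla_A\psi\|^2\ge\int\psi^2\Big(\operatorname{div}F-|F|^2-2\sum_{i<j}\mathbf k(x_i-x_j)\cdot(F_i-F_j)\Big).\tag{4.4}$$

**Step 1.** We have $1-\chi(r)\le Cr^2$. Together with the equation for $q$, this gives
$$|\mathbf k|\le\frac{\bar q}{|x|},\qquad|\nabla\mathbf k|\le\frac{C\bar q}{|x|^2},\qquad\operatorname{div}\mathbf k-|\mathbf k|^2\ge V_\varepsilon-2\pi\bar q\,\phi*\phi-C\beta_\varepsilon^2.$$
Since $\|\nabla_A\psi\|^2=\|\nabla\psi\|^2+\int\psi^2(|A|^2-\operatorname{div}A)$, we obtain
$$2\langle\psi,H_\varepsilon\psi\rangle\ge\|\nabla_A\psi\|^2-\int\psi^2\big(N\Lambda\|\mu_X*\phi\|^2+T_3+1\big).\tag{4.5}$$
Here $T_3=\sum\mathbf k(x_i-x_j)\cdot\mathbf k(x_i-x_l)$, summed over distinct $i,j,l$.

**Step 2.** We bound $T_3$ by a weighted version of the three-body Hardy inequality of [HHLT]. Lundholm and Rougerie [LR] used that inequality for a similar term in the anyon Hamiltonian.

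We need an elementary fact. Suppose that $|\mathbf b|\le1/d$ and $|\nabla\mathbf b|\le C/d^2$, where $d$ is the distance to a subspace. Then
$$|\mathbf b(P)-\mathbf b(P')|\le C|P-P'|\big/\min\{d(P),d(P')\}^2.\tag{4.6}$$

For a triple of particles, let $\varrho$ be the distance from $X$ to the subspace where they coincide. Thus $3\varrho^2$ is the sum of the squared sides of the triangle. Put $Y=\sum_{\text{triples}}\varrho^{-2}1_{\varrho\le2}$, and let $Y_i$ be the same sum over the triples containing $i$.

If $xy$ is the shortest side of the triangle $xyz$, the triple contributes to $T_3$ twice the quantity
$$\mathbf k(x-y)\cdot\big(\mathbf k(x-z)-\mathbf k(y-z)\big)+\mathbf k(z-x)\cdot\mathbf k(z-y).$$
By (4.6), $|T_3|\le C\bar q^2Y$.

Now use (4.4) with $F=n^{-2}\sum_{\text{triples}}\chi(\varrho/2)\nabla\log\varrho$. We have $\Delta\log\varrho=2\varrho^{-2}$. Each particle belongs to at most $n^2/2$ triples with $\varrho\le2$, and there are at most $n\Pi$ such triples. Hence
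$$\operatorname{div}F\ge n^{-2}(2Y-Cn\Pi),\qquad|F|^2\le Y/(2n^2).$$
Exchanging $x_i$ and $x_j$ turns $F_i$ into $F_j$. So (4.6) gives $|F_i-F_j|\le Cn^{-2}|x_i-x_j|(Y_i+Y_j)$. The last sum in (4.4) is therefore at most $C\bar qn\cdot n^{-2}Y\le C\alpha n^{-2}Y$.

For small $\alpha$ we conclude that $\int\psi^2Y\le n^2\|\nabla_A\psi\|^2+Cn\int\psi^2\Pi$. Thus
$$\int\psi^2T_3\le C\alpha^2\|\nabla_A\psi\|^2+C\alpha N\int\psi^2\|\mu_X*\phi\|^2.\tag{4.7}$$

**Step 3.** Use (4.4) with $F_i=(\varphi*\mathbf a)(x_i)$, where $\mathbf a=-\frac12\nabla\log(\rho+\delta)$. The exponential tail of $\varphi$ gives $|\nabla\varphi(x+y)|\le C_\eta\varphi(x)$ for $|y|\le1$. In particular $|\nabla\rho|\le C_\eta\rho$, and $|\partial_{x_i}\mathbf a|\le C_\eta/(N\delta)$. Integration by parts and Jensen's inequality give
$$\operatorname{div}F=2N\|\nabla u\|^2+O_\eta(\sqrt N),\qquad|F|^2\le N\int\rho|\mathbf a|^2\le N\|\nabla u\|^2.$$
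Let $n_i\le n$ count the particles within distance $1$ of $x_i$. The last sum in (4.4) is at most
$$C_\eta\bar q\sum_in_i\,(\varphi*|\mathbf a|)(x_i)\le C_\eta\bar q\,(n\Pi)^{1/2}N^{1/2}\|\nabla u\|\le C_\eta\sqrt\alpha\,N\|\rho\|\|\nabla u\|.$$
Therefore
$$\|\nabla_A\psi\|^2\ge N\int\psi^2\big(\|\nabla u\|^2-C_\eta\sqrt\alpha\,\|\rho\|\|\nabla u\|-o(1)\big).\tag{4.8}$$

**Step 4.** We have $\rho\le C\alpha$ and $0\le\rho^2-u^4\le4\sqrt\delta\rho^{3/2}$. Hence $\|\rho\|^2=\|u\|_4^4+o(1)$. This proves (4.3), because for $k\ge1$ some disc of radius $16R_k$ contains $\alpha N$ particles. Also $\|\mu_X*\phi\|\le\|\rho\|/(1-\eta)$.

Combine (4.5) and (4.7), keep $\eta\|\nabla_A\psi\|^2$, and apply (4.8) to the rest. Using (1.4), and taking $\alpha$ small in terms of $\eta$, we get
$$\tfrac2N\langle\psi_k,H_\varepsilon\psi_k\rangle\ge\tfrac\eta N\|\nabla_A\psi_k\|^2+\int\psi_k^2\big(E_k-o(1)R_k^{-2}\big),$$
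uniformly in $k$. Sum over $k$ with the IMS localization formula; the sums converge by Hardy's inequality. The localization error is another term $o(1)\sum R_k^{-2}\|\psi_k\|^2$. For $k\ge1$, (4.3) lets us absorb these errors by increasing $C_0$. ∎

### 4.2. The limiting energy

For a probability measure $\mu$, define
$$\mathcal E(\mu)=\begin{cases}\frac12\|\nabla\sqrt\mu\|^2-\frac\lambda2\|\mu\|^2,&\sqrt\mu\in H^1,\\-b,&\mu\text{ is a Dirac mass and }\lambda=\lambda_c,\\+\infty,&\text{otherwise.}\end{cases}$$

**Proposition 4.2.** *(a) Fix $r>0$. Suppose that, on $\operatorname{supp}\psi$, no disc of radius $r$ contains more than $2N/3$ particles. Then $\langle\psi,H_\varepsilon\psi\rangle\ge-N(Cr^{-2}+o(1))\|\psi\|^2$.*

*(b) Let $\Phi_N\in H^1$ be real unit vectors. If $\mu_X$ under $\Phi_N^2$ converges in law to a random probability measure $\mu$, then*
$$\liminf N^{-1}\langle\Phi_N,H_\varepsilon\Phi_N\rangle\ge\mathbb E\,\mathcal E(\mu).$$

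*Proof.* Suppose that $\mu_X$ gives mass at most $m<1$ to every disc of radius $r$. For small $R_0$, every $u_k^2$ gives mass at most $(1+m)/2$ to discs of radius $r/2$. For all small $\eta$ and $R_0$, (3.4) then yields
$$E_k\ge c_m\|\nabla u_k\|^2-C_mr^{-2}.\tag{4.9}$$
This proves (a).

For (b), call $e$ *admissible at $\mu$* if $\mu$ has a weak neighbourhood $O$ such that, for large $N$, we have $H_\varepsilon\ge Ne$ on functions supported in $\{\mu_X\in O\}$. We claim that every $e<\mathcal E(\mu)$ is admissible. This is clear if $\mu$ is a Dirac mass and $\lambda=\lambda_c$.

In all other cases, a bound of the form (4.9) holds near $\mu$; when $\lambda<\lambda_c$ it follows from (1.4). By (4.3), $E_k>2e+1$ for all $k\ge1$ once $R_0$ is small. As $\mu_X\to\mu$ and $N\to\infty$, $u_0$ converges to $u_*=\sqrt{\mu*\varphi_{R_0}}$ in $L^2\cap L^4$. Hence
$$\liminf E_0\ge(1-C_0\eta)\|\nabla u_*\|^2-\lambda\|u_*\|_4^4.$$
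As $R_0\to0$ and then $\eta\to0$, the right side tends to $2\mathcal E(\mu)$. When $\sqrt\mu\notin H^1$, this uses the coercivity in (4.9). The claim follows from (4.2).

The supremum $\underline{\mathcal E}(\mu)$ of the admissible values is lower semicontinuous, and $\underline{\mathcal E}\ge\mathcal E\ge-b$. Let $g\le\underline{\mathcal E}$ be bounded and continuous, and let $\delta>0$. Choose a compact set that contains $\mu_X$ with probability at least $1-\delta$ for all $N$. Cover it by finitely many open sets on which $H_\varepsilon\ge N(g(\mu_X)-\delta)$.

Apply IMS localization to this cover and to the complement of the compact set, where we use $H_\varepsilon\ge-B_\varepsilon$. The map $X\mapsto\mu_X$ is $N^{-1/2}$-Lipschitz for the bounded-Lipschitz metric, so the localization error is $O(1/N)$. The lower limit in (b) is thus at least $\mathbb Eg(\mu)-C_g\delta$. Let $\delta\to0$ and $g\uparrow\underline{\mathcal E}$. ∎

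## 5. The mean-field lower bound

**Proposition 5.1.** *Let $\theta_N<0$ and $\lambda_N\to\lambda<\infty$. Fix $t$, a control $W$ and a disc $D$. Uniformly over $h,f\in L^2$ supported in $D$,*
$$\|Z_t^\theta(h,f)\|_{L^N}\ge(1-o(1))\langle U_t^Wh,f\rangle.$$
*In particular, $\liminf\|Z_t^\theta(h,f)\|_{L^N}\ge\mathcal M_t^\lambda(h,f)$ for all fixed $h,f\ge0$.*

*Proof.* If $\lambda=0$, this is Jensen's inequality, so let $\lambda>0$. It suffices to treat sequences $h_N,f_N$ of probability densities on $D$ that converge weakly as measures.

Let $\mathbb Q$ be the probability law on paths obtained by weighting Brownian motion, started from $h_N$, with $e^{\lambda\int W(s,\omega_s)ds}f_N(\omega_t)$. By parabolic regularity, its marginal densities converge locally uniformly on $(0,t)\times\mathbb R^2$ to probability densities $\rho_s$. They are uniformly bounded for $s\in[\delta,t-\delta]$.

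Put $\tau=t/N^2$. Keeping the diagrams with at most one collision gives
$$e^{-\tau H}(X,Y)\ge G_\tau^{\otimes N}(Y-X)\Big(1+\sum_{i<j}k_N\Big(\frac{x_i-x_j}{\sqrt\tau},\frac{y_i-y_j}{\sqrt\tau}\Big)\Big),$$
where
$$k_N(x,y)=\frac1{G_2(y-x)}\int_{0<a<a'<1}G_{2a}(x)\,\mathfrak s^{\theta+\log\tau}(a'-a)\,G_{2(1-a')}(y)\,da\,da'.$$
For each $v>0$, we have $\int_0^v\mathfrak s^{\theta'}\sim4\pi/|\theta'|$ as $\theta'\to-\infty$. So $N\mathfrak s^{\theta+\log\tau}\to\lambda\delta_0$ weakly on $[0,1]$. It follows that $Nk_N\to k$ almost everywhere, where $\iint k(x,y)G_2(y-x)\,dx\,dy=\lambda$.

Replace $k_N$ by the smaller function $(k_N\wedge K/N)1_{|x|\le K}$. Let $S_l$ be the resulting sum over pairs in the $l$-th time step, and set $S_l=0$ for steps not contained in $[\delta,t-\delta]$. The semigroup property and Jensen's inequality under $\mathbb Q^{\otimes N}$ give
$$\log\frac{\|Z_t^\theta(h_N,f_N)\|_{L^N}}{\langle U_t^Wh_N,f_N\rangle}\ge\frac\lambda2\iint W^2-\lambda\iint W\rho+\frac1N\sum_l\mathbb E\big[S_l-\tfrac12S_l^2\big]-o(1).\tag{5.1}$$
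The density bound gives $\mathbb ES_l^2\le CN^{-2}(N^2\tau+N^4\tau^2)\le C\tau$. The quadratic terms are therefore negligible.

In the linear terms, rescale the relative coordinates and the increments by $\sqrt\tau$. Fatou's lemma gives
$$\liminf\frac1N\sum_l\mathbb ES_l\ge\frac12\int_\delta^{t-\delta}\|\rho_s\|^2ds\iint_{|x|\le K}(k\wedge K)\,G_2(y-x)\,dx\,dy.$$
Let $K\to\infty$ and $\delta\to0$. The lower limit of the left side of (5.1) is at least $\frac\lambda2\iint(W-\rho)^2\ge0$. ∎

## 6. The variational upper bound

**Proposition 6.1.** *Assume (2.3), and let $h,f\in L^2$. Then $\limsup\|Z_t^\theta(h,f)\|_{L^N}$ is at most $\mathcal M_t^\lambda(h,f)$ if $\lambda<\lambda_c$. It is at most $\max\{\mathcal M_t^{\lambda_c}(h,f),\mathcal D_t^b(h,f)\}$ if $\lambda=\lambda_c$.*

Call a smooth function $g$ *regular* if $g\asymp e^{-|x|}$ and all its derivatives are $O(e^{-|x|})$. Such functions are dense among the nonnegative functions in $L^2$.

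Put $S(\rho|g)=\int\rho\log(g/\sqrt\rho)$, with value $-\infty$ if $\rho$ has no density. When $\|g\|=1$, this is $-\frac12$ times the relative entropy of $\rho$ with respect to $g^2$. By Jensen's inequality,
$$S(\rho|g)\le\log\|g\|,\qquad S(\rho|g)+S(\rho|f)\le\log\langle g,f\rangle.\tag{6.1}$$
For a law $\pi$ on paths $\omega:[0,T]\to\mathbb R^2$ with marginals $\pi_s$, define
$$\mathcal A_T(\pi)=\int_0^T\big(\tfrac12\mathbb E_\pi|\dot\omega_s|^2+\mathcal E(\pi_s)\big)\,ds.$$

**Lemma 6.2.** *Let $g,f$ be regular. Suppose that $\lambda<\lambda_c$, or that no $\pi_s$ is a Dirac mass. Then*
$$S(\pi_0|g)-\mathcal A_T(\pi)\le\log\sup_W\|U_T^Wg\|,$$
$$S(\pi_0|g)+S(\pi_T|f)-\mathcal A_T(\pi)\le\log\mathcal M_T^\lambda(g,f).$$

*Proof.* We may assume that $S(\pi_0|g)$ and $\mathcal A_T(\pi)$ are finite. The marginals then have finite first moments. They also form a compact set. By (1.4) or (3.4), both $\int\|\nabla\sqrt{\pi_s}\|^2ds$ and $\int\|\pi_s\|^2ds$ are finite.

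Add to the path an independent vector $\delta\xi$, where $\xi$ has a regular density. Call the new marginals $\rho_s$. The kinetic energy is unchanged and the Fisher information does not increase. Let $a_s=\log(U_s^Wg/\sqrt{\rho_s})$, which has a bounded gradient. Differentiating along the paths and using $\int\partial_s\rho_s=0$, we find
$$\partial_sS(\rho_s|U_s^Wg)=\mathbb E\big[\nabla a\cdot\dot\omega+\tfrac12|\nabla a|^2\big]-\tfrac12\|\nabla\sqrt{\rho_s}\|^2+\lambda\langle W_s,\rho_s\rangle-\tfrac\lambda2\|W_s\|^2.$$
The expectation is at least $-\frac12\mathbb E|\dot\omega|^2$. Integrate in $s$ and apply (6.1) at time $T$.

Now let $\delta\to0$. For the boundary terms, use that convolution increases entropy and that $\log g$ and $\log f$ are Lipschitz. Finally let $W\to\pi$ in $L^2([0,T]\times\mathbb R^2)$. ∎

*Proof of Proposition 6.1.* Both sides are continuous in $h,f\in L^2$, so we take $h,f$ regular with unit norm. Choose $\varepsilon<\varepsilon_0(N)$ such that $M=\langle h^{\otimes N},e^{-tH_\varepsilon}f^{\otimes N}\rangle$ is within a factor $2$ of the moment.

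**Step 1.** We use the fluid formulation of Schrödinger bridges; see [CGP]. Put
$$\psi_s=e^{-sH_\varepsilon}h^{\otimes N},\quad\tilde\psi_s=e^{-(t-s)H_\varepsilon}f^{\otimes N},\quad\Phi=\sqrt{\psi\tilde\psi/M},\quad\Theta=\tfrac12\log(\tilde\psi/\psi).$$
By the Feynman–Kac formula, the spatial derivatives of $\Theta$ and $\log\Phi$ are bounded. Direct computation gives
$$\partial_s\Phi^2+\operatorname{div}(\Phi^2\nabla\Theta)=0,\qquad\partial_s\Theta+\tfrac12|\nabla\Theta|^2=H_\varepsilon\Phi/\Phi.$$
Let $\dot X_s=\nabla\Theta_s(X_s)$ with $X_0\sim\Phi_0^2$. Then $X_s\sim\Phi_s^2$. Integrating the derivative of $\mathbb E\Theta_s(X_s)$ yields
$$\log M=S(\Phi_0^2|h^{\otimes N})+S(\Phi_t^2|f^{\otimes N})-\int_0^t\big(\tfrac12\mathbb E|\dot X_s|^2+\langle\Phi_s,H_\varepsilon\Phi_s\rangle\big)ds.\tag{6.2}$$
Since $M\ge\langle h,G_t*f\rangle^N$ and $H_\varepsilon\ge-CN$, the entropies and the kinetic term are $O(N)$. By symmetry, the law of a single trajectory is tight. Hence so is the empirical measure of the $N$ trajectories. Let $\pi$ be a random limit point along a subsequence that realizes the upper limit.

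Divide (6.2) by $N$ and pass to the limit.

* The kinetic term is lower semicontinuous.
* The energy term is handled by Proposition 4.2(b) and Fatou's lemma.
* For the entropy, let $g\le-2S(\cdot|h)$ be bounded and continuous. The entropy inequality, Sanov's theorem and Varadhan's lemma give $-\frac2NS(\Phi_0^2|h^{\otimes N})\ge\mathbb Eg(\mu_{X_0})-o(1)$. The same holds at time $t$.

Therefore
$$\limsup\tfrac1N\log M\le\sup_\pi\big\{S(\pi_0|h)+S(\pi_t|f)-\mathcal A_t(\pi)\big\}.\tag{6.3}$$

**Step 2.** Consider a law $\pi$ for which the expression in (6.3) is finite. By Lemma 6.2, we may assume that $\lambda=\lambda_c$ and that some marginal is a Dirac mass. Let $\pi_{s_1}=\delta_x$ and $\pi_{t-s_2}=\delta_y$ be the first and last such marginals. Then $s_1,s_2>0$. Put $s=t-s_1-s_2$. Since $\mathcal E\ge-b$, the action between these two times is at least $|x-y|^2/2s-bs$. If $s=0$, then $x=y$, and this is a limiting case of the supremum defining $\mathcal D^b_t$.

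For the first interval, translate so that $x=0$. For $v<s_1$ put $r=1-v/s_1$ and $\omega'(v/r)=\omega(v)/r$. This defines a law $\pi'$ on paths indexed by $[0,\infty)$, with no Dirac marginal. The time integral of $\mathcal E$ is unchanged, and
$$\int_0^{v/r}|\dot\omega'|^2=\int_0^v|\dot\omega|^2+\frac{|\omega_v|^2}{s_1-v}-\frac{|\omega_0|^2}{s_1}\le\int_0^{s_1}|\dot\omega|^2-\frac{|\omega_0|^2}{s_1}.$$
Since $\mathcal E(\pi_v)\ge0$ for $v<s_1$, we obtain, for every $T$,
$$S(\pi_0|h)-\mathcal A_{s_1}(\pi)\le S(\pi'_0|h\gamma_{s_1,x})-\mathcal A_T(\pi').$$
Apply Lemma 6.2 to the regular function $h\gamma_{s_1,x}+\delta h$, and let $T\to\infty$ and $\delta\to0$. The left side is at most $\log\mathcal N(h\gamma_{s_1,x})$. The last interval is treated by time reversal. Adding the three bounds gives $\log\mathcal D_t^b(h,f)$. ∎

## 7. A product state with the exact growth rate

**Proposition 7.1.** *Suppose that $b_N\to b\in(0,\infty)$. There are scales $\ell_N\to0$ with $\log\ell_N=o(N)$, and unit vectors $v_N\ge0$ supported in $D(0,o(1))$, such that*
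$$\|v_N-Q_{\ell_N,0}\|\to0,\qquad\liminf_{N\to\infty}\ \inf_{s>0}\,[v_N,v_N]_s\ge1.$$

*Proof.* We use Proposition 4.1 with $R_0=1$. Write $o_\eta(1)$ for quantities that tend to zero when $N\to\infty$ and then $\eta\to0$. All bounds below are uniform in $s$ and $\varepsilon$.

Fix $s\ge1$, and let $\Psi$ be the normalization of $e^{-SH_\varepsilon}G_1^{\otimes N}$. The function $S\mapsto\log\|e^{-SH_\varepsilon}G_1^{\otimes N}\|$ is convex. By positivity its asymptotic slope is $B_\varepsilon$, as in [LW, Lemma 10.2]. For large $S$ we therefore have
$$\tfrac2N\langle\Psi,H_\varepsilon\Psi\rangle\le-b,\qquad\Psi=e^{-s(H_\varepsilon+B_\varepsilon)/2}\Psi'\ \text{ with }\|\Psi'\|\le2,\qquad\Psi=\mathbb E\,\mathsf u^{\otimes N},\tag{7.1}$$
where $\mathsf u$ is a nonnegative random function.

**Step 1: choice of a scale.** Let $\mathcal G_k$ be the part of the support of $\zeta_k(\mathsf r)$ where $E_k<-b/4$. On $\mathcal G_k$, (1.4) and (4.3) give
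$$\frac c\eta\le\|\nabla u_k\|^2\le(1+C\eta)\lambda_c\|u_k\|_4^4,\qquad\Lambda_k\ge(1-C_0\eta)\lambda_c,\qquad E_k\ge-C\eta\alpha R_k^{-2}.$$
By (4.1), $\mathcal G_k$ is empty unless $R_k\ge e^{-C\eta N}$.

By (4.2) and (7.1), the sum in (4.2), with $E_k+b/4$ in place of $E_k$, is at most $-b/2$. Only $O(N)$ of its terms can be negative. So there is a $k$ for which, writing $R=R_k$ and $\mathcal G=\mathcal G_k$,
$$\frac\eta N\|\nabla_A\Psi_k\|^2+\frac cN\le C\eta\alpha R^{-2}\|1_{\mathcal G}\Psi_k\|^2.\tag{7.2}$$
By (S) and (4.3), each $X\in\mathcal G$ has $\ell$ and $z$ with
$$\|\rho-Q_{\ell,z}^2\|_1=o_\eta(1),\qquad c\alpha^{-1/2}R\le\ell\le C\min\{R/\alpha,\sqrt\eta\}.\tag{7.3}$$

**Step 2: coarse graining.** Tile the plane by square cells of side $R'=\alpha^{-1/4}R$. Let $e_j$ be their $L^2$-normalized indicators, and let $P=\sum_j|e_j\rangle\langle e_j|$. For $X\in\mathcal G$, the histogram $P\mu_X$ satisfies
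$$\|P\mu_X-Q_{\ell,z}^2\|_1=o_\eta(1).\tag{7.4}$$
Indeed, let $x\sim\mu_X$ and $\xi\sim\varphi$ be independent, so that $x+R\xi\sim\rho$. These two points share a cell unless $|\xi|>\alpha^{-1/8}$, or $x+R\xi$ lies within $\alpha^{1/8}R'$ of a grid line. Both events have probability $o_\eta(1)$, by (7.3) and $R'\le C\alpha^{1/4}\ell$. Also $\|PQ_{\ell,z}^2-Q_{\ell,z}^2\|_1\le CR'/\ell$. This proves (7.4).

Let $\mathcal G'$ be the union of those products of $N$ cells that meet $\mathcal G$. Put $\psi=1_{\mathcal G'}\Psi_k$. Then $\psi$ is symmetric and $0\le\psi\le\Psi$. By (7.2), $\|\psi\|^2\ge e^{-C\eta N}$. With $P$ acting on the first particle, we claim that
$$\|(1-P)\psi\|^2\le C\alpha^{1/4}\|\psi\|^2.\tag{7.5}$$

Fix $x_2,\dots,x_N$ and a cell $\mathsf C$ such that $\mathsf C\times\{(x_2,\dots,x_N)\}\subset\mathcal G'$. We can write $A_1=-\nabla_1\log J$, where
$$1\le J(x_1)\le\prod_{j\ge2}\max\{1,R/|x_1-x_j|\}^{\bar q}.$$
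At most $C\sqrt\alpha N$ factors differ from $1$ on $\mathsf C$. Each function $\max\{1,R/|\cdot-x_j|\}$ has average at most $1+C\sqrt\alpha$ on $\mathsf C$. By Hölder's inequality, so does $J^4$. Hence $(J-1)^4\le J^4-1$ has average at most $C\sqrt\alpha$.

Let $g=\psi/J$. The Poincaré and Sobolev inequalities on $\mathsf C$ give
$$\|\psi-P\psi\|\le\|g-Pg\|+\|(J-1)g\|\le CR'\|\nabla g\|+C\alpha^{1/8}\|g\|.$$
On $\mathsf C$ we have $g\le\psi$ and $|\nabla g|\le|(\nabla_A\Psi_k)_1|$. Square, sum over the cells, integrate over the other particles, and use symmetry and (7.2). This proves (7.5).

**Step 3: counting.** The projections $|e_j\rangle\langle e_j|$ and $1_{\mathsf C_j}-|e_j\rangle\langle e_j|$ resolve the identity. Measure them for each particle in the state $\psi/\|\psi\|$, and call an outcome of the first kind *flat*. By (7.5), with probability at least $1/2$ all but $C\alpha^{1/4}N$ particles are flat. The observed cells are always those of some $X\in\mathcal G$.

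For such an outcome, let $n_j$ count the flat particles in cell $j$ if that cell lies within $\eta^{-1/4}\ell$ of $z$. Put $n_j=0$ for all other cells. Set
$$n_0=N-\sum_jn_j,\qquad v=\sum_j\sqrt{\frac{n_j}{N-n_0}}\,e_j.$$
By (7.3) and (7.4), $n_0=o_\eta(1)N$ and $\|v-Q_{\ell,z}\|=o_\eta(1)$. The support of $v$ lies in $D(z,C\eta^{1/4})$, and in a block of $d=d(\eta)$ cells. Up to lattice translations, there are at most $(N+1)^d$ families $(n_j)$.

Take a union bound over the families and over the labels of the particles involved, placing no condition on the other $n_0$ particles. The projections that occur preserve positivity, so we may replace $\psi$ by $\Psi$. With $\mathsf u'$ an independent copy of $\mathsf u$, this gives
$$\tfrac12\|\psi\|^2\le\sum_{(n_j)}\binom N{n_0}\frac{(N-n_0)!}{\prod_jn_j!}\ \mathbb E\Big[\langle\mathsf u,\mathsf u'\rangle^{n_0}\prod_j\big(\langle e_j,\mathsf u\rangle\langle e_j,\mathsf u'\rangle\big)^{n_j}\Big].$$
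The multinomial coefficient is at most $\prod_j\langle v,e_j\rangle^{-2n_j}$. The weighted AM–GM inequality gives
$$\prod_j\big(\langle e_j,\mathsf u\rangle/\langle v,e_j\rangle\big)^{n_j}\le\langle v,\mathsf u\rangle^{N-n_0}.$$
Put $\mathsf x_z=\langle\mathsf T_zv,\mathsf u\rangle\langle\mathsf T_zv,\mathsf u'\rangle$ and $\mathsf y=\langle\mathsf u,\mathsf u'\rangle$. For at least one translation class,
$$\sum_{z\in R'\mathbb Z^2}\mathbb E\big[\mathsf x_z^{N-n_0}\mathsf y^{n_0}\big]\ge e^{-o_\eta(1)N}.$$

**Step 4: the remaining particles.** Let $\vartheta=n_0/(N-1)$. By Hölder's inequality, the last sum is at most
$$\Big(\sum_z\mathbb E\,\mathsf x_z^N\Big)^{1-\vartheta}\Big(\sum_z\mathbb E\,\mathsf x_z\mathsf y^{N-1}\Big)^\vartheta.$$
The second sum is the expectation in $\Psi$ of the one-particle operator $\sum_z|\mathsf T_zv\rangle\langle\mathsf T_zv|\le d$. Hence
$$\sum_z\langle\mathsf T_zv^{\otimes N},\Psi\rangle^2=\sum_z\mathbb E\,\mathsf x_z^N\ge e^{-o_\eta(1)N}.$$
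By (7.1), Schur's test and (3.1), the left side is at most
$$4\sum_z\langle v^{\otimes N},e^{-s(H_\varepsilon+B_\varepsilon)}\mathsf T_zv^{\otimes N}\rangle\le C(R^{-2}+N)\,[v,v]_s^N.$$
So $[v,v]_s\ge e^{-o_\eta(1)}$ in the regularized model.

For given $N$ and $\eta$, the vector $v$ belongs to a finite list, up to translation. We may therefore keep $v$ fixed while $\varepsilon\to0$, and then $s\to\infty$, along subsequences. The first limit is justified by dominated convergence and (3.1). By monotonicity, the bound holds for all $s>0$. Finally, recentre $v$ and let $\eta\to0$ slowly with $N$. ∎

## 8. Droplet formation and the proof of Theorem 2.2

Assume (2.3) with $\lambda=\lambda_c$. There are $\ell_N\to0$ with $\log\ell_N=o(N)$ such that $Q_z^N:=Q_{\ell_N,z}$ satisfies
$$(Q_0^N,Q_0^N)_s\to1\quad\text{uniformly for bounded }s.\tag{8.1}$$
If $b>0$, this follows from Proposition 7.1, (3.1) and monotonicity in $s$. If $b=0$, apply Proposition 5.1 with $W=Q_{\ell,0}^2$ and let $\ell\to0$ slowly.

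Truncate $Q_0^N$ to $D(0,\sqrt{\ell_N})$ and use (3.1) again. If $x_N\to x$, $y_N\to y$ and $s_N\to s>0$, we obtain
$$(Q^N_{x_N},Q^N_{y_N})_{s_N}\ge e^{-|x-y|^2/2s}-o(1).\tag{8.2}$$

**Lemma 8.1.** *There are times $\tau_N=o(\ell_N)$ such that, uniformly in $h,f,z,s,s'$,*
$$(h,f)_{s+\tau_N+s'}\ge(h,Q_z^N)_s\,(Q_z^N,f)_{s'}-o(1)\|h\|\|f\|.$$

*Proof.* Rescaling by $\ell_N$ changes $\theta$ by $o(N)$, so the limit $\lambda_c$ is unchanged. Apply Proposition 5.1 at this scale, with $W=Q^2$, on a large disc and for a large time $T$. Let the radius and $T$ tend to infinity slowly. By (3.3), $\tau_N=T_N\ell_N^2$ satisfies
$$(w,w')_{\tau_N}\ge\langle w,Q_z^N\rangle\langle Q_z^N,w'\rangle-o(1)\|w\|\|w'\|\qquad\text{for all }w,w'\ge0.$$
Now apply Lemma 3.2 at both ends, with $g=Q_z^N$. ∎

**Lemma 8.2.** *Let $f\in L^2$ and $0<a<\mathcal N(f\gamma_{s,x})$. There are $x_N\to x$ such that $(Q^N_{x_N},f)_s\ge e^{-bs}a-o(1)$.*

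*Proof.* Take $x=0$ and put $g=f\gamma_{s,0}$. Lemma 3.3 gives $T,\ell,z$ with $\mathcal M_T^{\lambda_c}(g,Q_{\ell,z})>a$. Set $r=\ell/\ell_N$ and $x_N=z/r$. Proposition 5.1, applied at scale $1/r$, gives
$$(Q^N_{x_N},g^{(1/r)})_{T/r^2}\ge a-o(1).$$
For large $N$ we have $T/r^2+\tau_N<s/r$. Lemma 8.1 and (8.1) therefore give the same bound at time $s/r$. Lemma 3.1(b) completes the proof. ∎

*Proof of Theorem 2.2.* First let $h,f\in L^2$. For $\lambda<\lambda_c$, combine Propositions 5.1 and 6.1.

Let $\lambda=\lambda_c$, and fix $s_1,s,s_2,x,y$ as in the definition of $\mathcal D_t^b$. Use Lemma 8.2 on the two outer intervals. Use (8.2) on a middle interval of length $s-2\tau_N$. Join the three pieces by Lemma 8.1. This gives $\liminf\|Z_t^\theta(h,f)\|_{L^N}\ge\mathcal D_t^b(h,f)$. With Propositions 5.1 and 6.1, the limit equals $\max\{\mathcal M_t^{\lambda_c},\mathcal D_t^b\}$ for every $b\ge0$.

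It remains to see that $\mathcal D_t^0\le\mathcal M_t^{\lambda_c}$. Substituting $V=\lambda W$ shows that $\mathcal M_t^\lambda$ is nondecreasing in $\lambda$. By the subcritical case and (1.3), we can let $\lambda_N\uparrow\lambda_c$ so slowly that $b_N\to0$ and the norms have upper limit at most $\mathcal M_t^{\lambda_c}$. The previous paragraph applies to this sequence, which proves the inequality.

Finally, let $(h,f)$ satisfy (UBH). For unit squares $\mathsf C,\mathsf C'$, Lemma 3.1(d) gives $(1_{\mathsf C},1_{\mathsf C'})_t\le e^{-\operatorname{dist}(\mathsf C,\mathsf C')^2/2t}$. By Minkowski's inequality, the norms are bounded, and truncating $h,f$ to a large disc changes them uniformly little. The quantities $\mathcal M$ and $\mathcal D$ are the increasing limits of their values on these truncations. ∎

## 9. Proof of Theorem 2.1

Put $T=tb_N$, $\tilde h=h(\cdot/\sqrt{b_N})$ and $\tilde f=f(\cdot/\sqrt{b_N})$. By Lemma 3.1(a),
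$$\mathbb E[Z_t^\theta(h,f)^N]=b_N^{-N}\,\mathbb E[\tilde Z^N],\qquad\tilde Z:=Z_T^{\theta-\log b_N}(\tilde h,\tilde f).\tag{9.1}$$
The rescaled system has binding energy exactly $N$, so it satisfies (2.3) with $b=1$. In this section, $H$, $Z_T$ and all brackets refer to that system, while $b_N$ keeps its original meaning. Note that $T\to\infty$.

### 9.1. The contribution of one droplet

**Lemma 9.1.** *Let $g=1_{D(0,K)}$ with $K$ fixed, and let $T=T_N\to\infty$. Then*
$$e^{-1}\mathcal N(g\gamma_{1/2,0})^2\le\liminf\,[g,g]_T\le\limsup\,[g,g]_T\le\mathfrak c.$$
*The left side tends to $\mathfrak c$ as $K\to\infty$.*

*Proof.* Fix $T_0$. Monotonicity and (3.1) give $[g,g]_T\le(1+o(1))e^{2K^2/T_0}(g,g)_{T_0}$. By scaling, $\mathcal N(\gamma_{s,x})^2=2es\,\mathfrak c$. Hence
$$e^{-T_0}\mathcal D^1_{T_0}(g,g)\le\sup_{s>0}\,2es\,e^{-2s}\mathfrak c=\mathfrak c.$$
Also $\mathcal M_{T_0}^{\lambda_c}(g,g)\le\|g\|^2$. Apply Theorem 2.2 and let $T_0\to\infty$. This proves the upper bound.

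For the lower bound, let $0<a<\mathcal N(g\gamma_{1/2,0})$. Lemmas 8.2 and 3.2, with $s=1/2$, give $x_N\to0$ and $w\ge0$ such that
$$\|w\|\le\|g\|,\qquad\langle w,Q^N_{x_N}\rangle\ge e^{-1/2}a-o(1),\qquad(g,\mathsf T_zg)_T\ge(w,\mathsf T_zw)_{T-1}\ \text{ for all }z.$$
These properties survive if we truncate $w$ to the unit disc. Thus $[g,g]_T\ge p(w)^2$, where $p(w):=[w,w]_{T-1}^{1/2}$.

By Section 3.3 and the Cauchy–Schwarz inequality, $p$ is monotone and sublinear. On functions supported in the unit disc, Lemma 3.1(c) gives $p\le C^{1/N}\|\cdot\|$. Let $v=\mathsf T_{x_N}v_N$, with $v_N$ from Proposition 7.1. Since $v\le|v-\delta w|+\delta w$,
$$1-o(1)\le p(v)\le C^{1/N}\big(1-\delta\langle v,w\rangle+\delta^2\|g\|^2\big)+\delta\,p(w).$$
Let $N\to\infty$ and then $\delta\to0$. We get $\liminf p(w)\ge e^{-1/2}a$. ∎

### 9.2. The cost of splitting

Let $\mathsf C_j$ be the unit square centred at $j\in\mathbb Z^2$. Put $\Xi^d=1_{\mathsf C_0}^{\otimes\lfloor N/2\rfloor}\otimes1_{\mathsf C_d}^{\otimes\lceil N/2\rceil}$.

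**Lemma 9.2.** *There are $K_0,c,C>0$ such that, for large $N$ and $T$,*
$$\langle\!\langle\Xi^d,\Xi^{d'}\rangle\!\rangle_T\le C^Ne^{-cN(|d|\vee|d'|)}\qquad\text{whenever }|d|\vee|d'|\ge K_0\text{ and }|d'|\le T.$$

*Proof.* Suppose first that $K_0\le|d|\le50T$. Put $s_0=|d|/100$ and $\sigma(X)=N^{-1/2}\operatorname{dist}(X,\operatorname{supp}\Xi^d)$.

If $\sigma(X)\le2s_0$, at most $N/100$ particles are farther than $|d|/5$ from their squares. Then no disc of radius $K_0/5$ contains more than $2N/3$ particles. For $K_0$ large, Proposition 4.2(a) and IMS localization give
$$H_\varepsilon+B_\varepsilon\ge\tfrac N2\,1_{\sigma\le s_0}-1.$$
Apply (3.2) for $0\le s\le s_0$, with $F_s=\frac N4\max\{s,\min\{\sigma,s_0\}\}$. We have $\partial_sF+\frac12|\nabla F|^2\le\frac N21_{\sigma\le s_0}$. Moreover $F_0=0$ on $\operatorname{supp}\Xi^d$, and $F_{s_0}=Ns_0/4$ everywhere. Letting $\varepsilon\to0$, we get
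$$\|e^{-s_0(H+N)}\Xi^d\|\le e^{s_0-Ns_0/4}.$$
Monotonicity and (3.1) now give
$$\langle\!\langle\Xi^d,\Xi^d\rangle\!\rangle_T\le\langle\!\langle\Xi^d,\Xi^d\rangle\!\rangle_{2s_0}\le C^Ne^{-cN|d|}.$$
The same holds for $d'$ if $|d'|\ge K_0$, and the diagonal values never exceed $4$. The Cauchy–Schwarz inequality settles all cases with $|d|\le50T$.

If $|d|>50T$, every translate of $\operatorname{supp}\Xi^{d'}$ is at distance at least $c\sqrt N|d|$ from $\operatorname{supp}\Xi^d$. Apply Lemma 3.1(d) and (3.1) with the translation that aligns the barycentres. This gives the bound $CTe^{N/T}e^{-cN|d|^2/T}$, which suffices. ∎

### 9.3. Completion of the proof

We first take $f\in C_c$. We treat two cases together: either $t$ is fixed and $h$ is bounded and continuous, or $h=1$ and $t=t_N\ge1$ is arbitrary. Write $m=m_t(h,f)$.

Fix $K$. Let $h_j$ and $f_k$ be the suprema, or the infima, of $\tilde h$ on $D(j,K)$ and of $\tilde f$ on $D(k,K)$. For any $|a_{jk}|\le2K$,
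$$\sum_{j,k}(h_jf_k)^NG_{T/N}(k-j+a_{jk})=b_N\,(m+o(1))^N,\tag{9.2}$$
whether $j,k$ range over $\mathbb Z^2$ or over $3K\mathbb Z^2$.

To prove the upper bound in (9.2), note that only $O(b_N)$ values of $k$ contribute. Given $\delta>0$, there is $\delta'>0$ such that each term is at most $\frac NT(m+\delta)^Ne^{-\delta'|k-j|^2/T}$ for large $N$. For the lower bound, at least $c_\delta b_NT$ pairs lie near a rescaled maximizer. Each contributes at least $T^{-1}(m-\delta)^N$.

**Lower bound.** The discs $D(j,K)$, $j\in3K\mathbb Z^2$, are disjoint. Hence
$$\tilde Z^N\ge\sum_{j,k}Z_T(\tilde h1_{D(j,K)},\tilde f1_{D(k,K)})^N.$$
Apply (3.1), (9.2) and Lemma 9.1, and then let $K\to\infty$. This gives
$$\mathbb E\tilde Z^N\ge b_Ne^{TN}(\mathfrak cm-o(1))^N.\tag{9.3}$$

**Upper bound.** Write $\tilde Z=\sum_{j,k}Z_{jk}$, where $Z_{jk}=Z_T(\tilde h1_{\mathsf C_j},\tilde f1_{\mathsf C_k})$. Expanding around the largest term gives $\tilde Z\le Z'+Z''$, where
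$$Z'=\max_{j,k}Z_T(\tilde h1_{D(j,K)},\tilde f1_{D(k,K)}),\qquad Z''=\sum_{|d|\vee|d'|>K-1}\ \max_{j,k}\,\big(Z_{jk}\wedge Z_{j+d,k+d'}\big).$$
Bound the $N$-th power of each maximum by the sum of the $N$-th powers. For fixed $K$, (3.1), (9.2) and Lemma 9.1 give
$$\mathbb EZ'^N\le b_Ne^{TN}(\mathfrak cm+o(1))^N.$$
By (1.2) and (3.1), the $(d,d')$ term of $Z''$ has $N$-th moment at most
$$\sum_{j,k}\mathbb E\big[Z_{jk}^{\lfloor N/2\rfloor}Z_{j+d,k+d'}^{\lceil N/2\rceil}\big]\le C^Nb_Ne^{TN}\langle\!\langle\Xi^d,\Xi^{d'}\rangle\!\rangle_T.$$
This term vanishes unless $|d'|\le C\sqrt{b_N}\le T$. Lemma 9.2 and Minkowski's inequality yield
$$\|Z''\|_{L^N}\le Ce^{-cK}\,b_N^{1/N}e^T,\qquad\text{uniformly in }K\ge K_0+1.\tag{9.4}$$
Letting $N\to\infty$ and then $K\to\infty$ shows that (9.3) holds with equality. By (9.1), this is the asserted formula in both cases.

**Parts (i) and (ii).** Let $f\le CG_\nu$ be continuous. Its part outside a large disc is bounded by $\sum_k\delta_k\mathsf T_kg$, with a fixed $g\in C_c$ and with $\sum_k\delta_k$ arbitrarily small. By translation invariance, this part contributes at most $\|h\|_\infty\|Z_t^\theta(1,g)\|_{L^N}\sum_k\delta_k$ to the norm. This proves (ii) and the equality in (i).

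The inequality in (i) follows by comparing $(h,f)$ with the pair $(\|h\|_\infty,\ \|f\|_\infty\wedge CG_\nu)$.

**Part (iii).** Now $b_N$ grows exponentially, by (1.3). Write $\mathbb E\tilde Z^N$ as the integral of $\tilde h^{\otimes N}(X)e^{-TH}(X,Y)\tilde f^{\otimes N}(Y)$. Let $M'$ be the part of this integral where both $X$ and $Y$ have diameter at most $2N$. Taking $K=N$ above, we have $\mathbb EZ'^N\le M'\le\mathbb E\tilde Z^N$. By (9.3) and (9.4), $M'=(1+o(1))\,\mathbb E\tilde Z^N$.

On this set, $\tilde h(x_i)\tilde f(y_i)$ differs from its value at the barycentres by $O(N/\sqrt{b_N})=o(1/N)$. The diameter condition involves only relative coordinates. Separating the centre of mass therefore gives
$$M'=A_N'\iint\big(h(x)f(y)+o(1/N)\big)_+^N\,G_{t/N}(y-x)\,dx\,dy.$$
Here $y$ ranges over a bounded set, and $A_N'$ does not depend on $h$ or $f$. The region where $h(x)f(y)\le m/2$ is exponentially negligible. Elsewhere the error is a factor $1+o(1)$. This proves the formula in (iii), and comparison with (ii) gives $A_N^{1/N}\to\mathfrak c$. ∎
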